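\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Tr}{\mathop{\mathrm{Tr}}\nolimits}
\newcommand{\Proj}{\mathop{\mathrm{Proj}}\nolimits}
\newcommand{\Sep}{\mathrm{Sep}}
\newcommand{\PPT}{\mathrm{PPT}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ee}{\mathbb{E}}
\newenvironment{proofof}[1]{\trivlist\item[\hskip\labelsep{\bf #1.}]}{\hfill$\square$\endtrivlist}
\begin{document}

\title{No Finite Reversible Generating Set\\ for PPT and Non-Entangling Operations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that no finite family of pure states reversibly generates all tripartite pure states, even if we allow every channel that creates no entanglement across any cut. Under PPT operations no countable family suffices, already for three qubits. The proof bounds the size of typical projections by a pressure, in which weakly entangled states take the place of the trace.
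\end{abstract}

\section{Introduction}
Many copies of a bipartite pure state can be reversibly exchanged for EPR pairs by local operations and classical communication (LOCC) \cite{bbps}. Bennett et al.\ \cite{bprst} asked whether a finite family of states can play this role for three or more parties. EPR pairs do not suffice \cite{lpsw}, nor do EPR pairs together with the GHZ state \cite{avc}. It was then hoped that the much larger class of PPT operations would admit a finite reversible generating set. Ishizaka and Plenio \cite{ip} showed that the W state and EPR pairs do not form one, and left open whether the GHZ state and EPR pairs do. The general question is recorded as open in \cite{pv}, and we know of no later answer. For bipartite {\it mixed} states, irreversibility was proved under PPT operations by Wang and Duan \cite{wd}, and under non-entangling operations by Lami and Regula \cite{lr}.

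In this paper, we answer the question for PPT operations in the negative, and do the same for the largest classes of channels that preserve separability or the PPT property across each cut. One step resembles Ogata's proof of the quantum Shannon-McMillan theorem \cite{og}. There the variational principle supplies an extensive observable $h$, and the trace $\tau(F)$ of its typical spectral projection is bounded in terms of the pressure $\log\tau(e^{-h})$. That bound survives if $\tau$ is replaced by any state. We let this state range over all states unentangled across one cut, with a penalty for entanglement across a second cut. Varying the penalty gives a family of notions of {\it size} for typical projections, and hence a family of conserved quantities. For our product states the optimal $h$ is explicit, so the work lies in estimating the pressure and showing that the estimate is nearly sharp.

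Several other ingredients are borrowed. Penalizing a reference state by its negativity goes back to Rains \cite{ra}. The passage from a pure state to a two-party marginal is modelled on \cite{lpsw}, \cite{pvp}. Playing the standard robustness \cite{vt} against the partial transpose is the method of \cite{lr}.

We consider three parties $A,B,C$ with finite-dimensional Hilbert spaces. For $X\in\{A,B,C\}$, let $\Gamma_X$ be the partial transposition on $X$. Let $\Sep_X$ be the cone of positive operators separable between $X$ and the other two parties, and $\PPT_X\supset\Sep_X$ the cone of $\omega\ge0$ with $\omega^{\Gamma_X}\ge0$. Throughout, either $K_X=\Sep_X$ for all $X$, or $K_X=\PPT_X$ for all $X$. A channel is {\it admissible} if it maps $K_X$ into $K_X$ for each $X$. A channel $\Lambda$ is a {\it PPT operation} if $\Gamma_X\Lambda\Gamma_X$ is completely positive for each $X$. PPT operations are admissible for the second choice of cones, and they are closed under tensor products. We write $[v]=|v\rangle\langle v|$, and identify a unit vector with its state. An {\it effect} is an operator $0\le T\le1$.

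A {\it source} is a formal product $\Theta=\theta_1^{x_1}\cdots\theta_m^{x_m}$ of tripartite states, with $x\in\rr_+^m=[0,\infty)^m$. A {\it realization} of it is a sequence $\Theta_n=\bigotimes_i\theta_i^{\otimes k_i(n)}$ with $k_i(n)/n\to x_i$. If all $\theta_i$ are pure, we call $\Theta$ pure and set $s_X(\Theta):=\sum_ix_iS(\Tr_X\theta_i)$, where $S$ is the von Neumann entropy.
\begin{defn}
Fix a class of channels. We write $\Theta\to\Xi$ if there are realizations $\Theta_n,\Xi_n$, integers $j_n=o(n)$ and channels $\Lambda_n$ in the class with
\[
\lim_{n\to\infty}\|\Lambda_n(\Theta_n\otimes{\rm GHZ}^{\otimes j_n})-\Xi_n\|_1=0 .
\]
The sources are equivalent if $\Theta\to\Xi$ and $\Xi\to\Theta$. A family of states generates $\psi$ if $\psi^1$ is equivalent to a source made of finitely many members of the family.
\end{defn}
The GHZ states account for a sublinear amount of quantum communication, as in \cite{bprst}.

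For a self-adjoint $\omega$, set
\[
N(\omega):=\min\{\Tr(Y+Z)\mid \omega=Y-Z,\ Y,Z\in K_A\}.
\]
This is a norm, it is contracted by admissible channels, and
\begin{align}\label{neg}
N(\omega)\ge\|\omega^{\Gamma_A}\|_1\ge\|(\Tr_C\omega)^{\Gamma_A}\|_1 .
\end{align}
For $t\ge2$, define the size of an effect $T$ by
\[
|T|_t:=\sup_{0\ne\omega\in K_C}\frac{\Tr(\omega T)}{(\Tr\omega)^{1/t}N(\omega)^{1-1/t}}.
\]
Let $e_t(\Theta)$ be the supremum of all $r$ for which there are effects $T_n$ with
\[
\lim_n\Tr(\Theta_nT_n)=1,\qquad \limsup_n\frac1n\log|T_n|_t\le-r .
\]
This exponent is a monotone.
\begin{prop}\label{mono}
The number $e_t(\Theta)$ is finite, and depends neither on the realization nor on factors with exponent zero. For fixed $\theta_1,\ldots,\theta_m$, it is a positively homogeneous Lipschitz function of $x\in\rr_+^m$. If $\Theta\to\Xi$ by admissible channels, then $e_t(\Theta)\ge e_t(\Xi)$.
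\end{prop}
We will evaluate it on the three-qubit states
\[
\psi_\kappa:=\sqrt{\tfrac{1+\kappa}2}\,\phi_+\otimes|+\rangle+\sqrt{\tfrac{1-\kappa}2}\,\phi_-\otimes|-\rangle,\qquad 0<\kappa<1 .
\]
Here $\phi_\pm=(|00\rangle\pm|11\rangle)/\sqrt2$ belongs to $AB$, and $|\pm\rangle$ is an orthonormal basis for $C$. Set $\rho_\kappa:=\Tr_C[\psi_\kappa]$. For a positive operator $D$ on $AB$, which plays the role of $e^{-h}$, define the pressure
\[
P_t(D):=\log\sup_\sigma\frac{\Tr(\sigma D)}{\|\sigma^{\Gamma_A}\|_1^{1-1/t}},
\]
where $\sigma$ runs over the states on $AB$.
\begin{prop}\label{pres}
For $t\ge2$, $0<\eta<1$ and $\kappa_1,\ldots,\kappa_L\in(0,1)$,
\[
P_t(\rho_{\kappa_1}\otimes\cdots\otimes\rho_{\kappa_L})\le-L\log2+\frac1\eta\sum_{i=1}^L\kappa_i^{2t/(1+\eta)}.
\]
\end{prop}
Both propositions are proved in Section \ref{sp}. Our result is the following.
\begin{thm}\label{main}
\begin{description}
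\item[(i)] For either choice of the cones $K_X$, no finite family of pure states generates all tripartite pure states under admissible channels.
\item[(ii)] Under PPT operations, no countable family of states, pure or mixed, generates all the three-qubit states $\psi_\kappa$, $0<\kappa<1$.
\end{description}
\end{thm}
Each statement passes to any smaller class of channels, such as separable operations or LOCC. Each also passes to more than three parties, by merging all parties but the first two.

\section{Reversible generating sets}
We begin with an estimate like that of \cite{og}, for an arbitrary reference state.
\begin{lem}\label{typ}
Let $\Theta$ be a pure source, $X$ a party and $\delta>0$. Put $s=s_X(\Theta)$ and $\rho_n=\Tr_X[\Theta_n]$. There are vectors $v_n$ with $\|v_n\|\le1$ and $\|v_n-\Theta_n\|\to0$, whose Schmidt rank across $X$ is at most $e^{n(s+\delta)}$, such that for all $\omega\in\PPT_X$,
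\begin{align}\label{two}
\Tr(\omega[v_n])\le e^{-n(s-\delta)}\Tr\omega,\qquad
\Tr(\omega[v_n])\le e^{2n\delta}\Tr\big((\Tr_X\omega)\rho_n\big).
\end{align}
\end{lem}
\begin{proofof}{Proof}
The minimum in the variational principle $S(\rho)=\min_a\{\log\Tr e^{-a}+\Tr\rho a\}$, taken on the support of $\rho$, is attained at $a=-\log\rho$. Let $h_n=-\log\rho_n$ be the sum of these one-copy observables, and let
\[
F_n:=\Proj\left[\tfrac1nh_n\in(s-\delta,s+\delta)\right]
\]
be its spectral projection inside the support of $\rho_n$. In the state $\rho_n$, the observable $h_n$ has mean $ns+o(n)$ and variance $O(n)$. Hence $\Tr\rho_nF_n\to1$, and $v_n:=(F_n\otimes1_X)\Theta_n$ satisfies $\|v_n-\Theta_n\|\to0$. From $F_n\le e^{n(s+\delta)}e^{-h_n}$ we get
\begin{align}\label{rk}
\Tr(\sigma F_n)\le e^{n(s+\delta)}\Tr(\sigma\rho_n)\qquad\text{for all }\sigma\ge0.
\end{align}
The case $\sigma=1$ bounds the Schmidt rank.

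The squared Schmidt coefficients $p_y$ of $v_n$ are at most $e^{-n(s-\delta)}$. The operator $[v_n]^{\Gamma_X}$ is supported under $F_n\otimes1_X$, and its nonzero eigenvalues are $p_y$ and $\pm\sqrt{p_yp_z}$. So $[v_n]^{\Gamma_X}\le e^{-n(s-\delta)}F_n\otimes1_X$. Pairing this with $\omega^{\Gamma_X}\ge0$ gives
\[
\Tr(\omega[v_n])\le e^{-n(s-\delta)}\Tr\big((\Tr_X\omega)F_n\big).
\]
Now (\ref{two}) follows from $F_n\le1$ and (\ref{rk}).
\end{proofof}
The next construction is standard (see \cite{vt}).
\begin{lem}\label{sep}
Let $\{\xi_y\}$, $\{\xi'_y\}$ be orthonormal systems on the two sides of a cut, and $a_y,b_y\ge0$. Then
\begin{align}\label{ph}
\Big[\sum_ya_yb_y\,\xi_y\otimes\xi'_y\Big]+\Big(\sum_ya_y^2[\xi_y]\Big)\otimes\Big(\sum_yb_y^2[\xi'_y]\Big)
\end{align}
is separable. If a vector $v$ has Schmidt rank at most $d$ across $X$, then $[v]\le\omega$ for some $\omega\in\Sep_X$ with $\Tr\omega\le(1+d)\|v\|^2$. If $X=A$, then also $N([v])\le3d\|v\|^2$.
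\end{lem}
\begin{proofof}{Proof}
Average $[\sum_ya_y\zeta_y\xi_y]\otimes[\sum_yb_y\bar\zeta_y\xi'_y]$ over independent uniform phases $\zeta_y$, and add $\sum_ya_y^2b_y^2[\xi_y]\otimes[\xi'_y]$. The result is (\ref{ph}). For $v=\sum_y\sqrt{p_y}\,\xi_y\otimes\xi'_y$, take $a_y=b_y=p_y^{1/4}$. The second term of (\ref{ph}) is then a positive product operator of trace $(\sum_y\sqrt{p_y})^2\le d\|v\|^2$. This gives both remaining claims.
\end{proofof}
\begin{lem}\label{ent}
If $\Theta,\Xi$ are pure sources and $\Theta\to\Xi$ by admissible channels, then $s_X(\Theta)\ge s_X(\Xi)$ for each $X$.
\end{lem}
\begin{proofof}{Proof}
Regard the GHZ states as a factor of $\Theta$ with exponent zero. Let $v_n,w_n$ be the vectors of Lemma \ref{typ} for $\Theta,\Xi$. By Lemma \ref{sep}, $[v_n]\le\omega_n\in\Sep_X$ with $\Tr\omega_n\le2e^{n(s_X(\Theta)+\delta)}$. As $\Lambda_n(\omega_n)\in\PPT_X$, (\ref{two}) gives
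\[
1-o(1)\le\Tr(\Lambda_n(\omega_n)[w_n])\le2e^{n(s_X(\Theta)-s_X(\Xi)+2\delta)}.
\]
Here $\delta>0$ is arbitrary.
\end{proofof}

Fix $\kappa_1,\ldots,\kappa_M\in(0,1)$. For $x\in\rr_+^M$ write $|x|=\sum_ix_i$ and
\[
\Psi^x:=\psi_{\kappa_1}^{x_1}\cdots\psi_{\kappa_M}^{x_M},\qquad g_t(x):=|x|\log2-e_t(\Psi^x).
\]
Note that $|x|\log2=s_A(\Psi^x)$. The main lemma says that the decay of $g_t(x)$ in $t$ detects the largest parameter occurring in $\Psi^x$.

We use the following notation. For $y\in\{\pm1\}^L$ and $u\in\mathbb Z_2^L$, put $y^u=\prod_iy_i^{u_i}$ and
\[
\phi_y:=\bigotimes_i\phi_{y_i}=2^{-L/2}\sum_uy^u|u,u\rangle .
\]
Functions on $\{\pm1\}^L$ are expanded as $f(y)=\sum_w\hat f(w)y^w$.
\begin{lem}\label{key}
For each $0<\eta<1$ there is $t_0$ such that, for all $t\ge t_0$ and $x\in\rr_+^M$,
\[
\max_ix_i\kappa_i^{2t(1+\eta)}\le g_t(x)\le\frac1\eta\sum_ix_i\kappa_i^{2t/(1+\eta)}.
\]
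\end{lem}
\begin{proofof}{Proof}
Let $\Psi_n$ be the realization with $k_i=\lfloor nx_i\rfloor$, and put $L=\sum_ik_i$.

For the upper bound, take $T_n=[v_n]$ from Lemma \ref{typ} with $X=C$. By (\ref{neg}), (\ref{two}) and Proposition \ref{pres},
\[
\log|T_n|_t\le2n\delta+P_t(\rho_n)\le2n\delta-L\log2+\frac1\eta\sum_ik_i\kappa_i^{2t/(1+\eta)}.
\]
Divide by $n$, and let $n\to\infty$ and then $\delta\to0$.

For the lower bound, we construct an $\omega\in\Sep_C$ which gives large weight to every typical effect. Write
\[
\Psi_n=\sum_y\sqrt{p(y)}\,\phi_y\otimes|y\rangle .
\]
Under the probability $p$, the $L$ signs are independent, and a sign belonging to a copy of $\psi_\kappa$ has mean $\kappa$.

Fix $i$ and an odd integer $\ell$. Among the $k_i$ signs belonging to $\psi_{\kappa_i}$, choose $q=\lfloor k_i/\ell\rfloor$ disjoint blocks of length $\ell$. Let $\bar y_1,\ldots,\bar y_q$ be the block averages, and set
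\[
f(y):=\prod_{j=1}^q\ell\,\bar y_j^{\,2}.
\]
Since $\ell$ is odd, $f>0$. The Fourier coefficients of $f$ are nonnegative, with $\hat f(0)=1$ and $\sum_w\hat f(w)=f(1,\ldots,1)=\ell^q$. Let $c_\ell:=\ee\log|\bar y|$, where $\bar y$ is the average of $\ell$ independent signs of mean $\kappa_i$. For $\delta>0$, put
\[
\gamma:=e^{q(\log\ell+2c_\ell-\delta)}\le\ell^q,\qquad {\cal T}:=\{y\mid f(y)\ge\gamma\}.
\]
By the law of large numbers, $p({\cal T})\to1$. (If $x_i=0$, then $f=\gamma=1$.) Hence $\Psi'_n:=\sum_{y\in\cal T}\sqrt{p(y)}\,\phi_y\otimes|y\rangle$ satisfies $\|\Psi'_n-\Psi_n\|\to0$.

Apply (\ref{ph}) to the systems $\{\phi_y\}$, $\{|y\rangle\}$, with
\[
a_y^2=2^{-L}f(y),\qquad b_y^2=1_{\cal T}(y)\,\gamma\,p(y)/f(y).
\]
We have $\sum a_y^2=1$ and $\sum b_y^2\le1$. We obtain
\[
\omega:=2^{-L}\gamma[\Psi'_n]+\alpha\otimes\beta\in\Sep_C,\qquad\Tr\omega\le2,
\]
where $\beta\ge0$, $\Tr\beta\le1$, and
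\[
\alpha=\sum_y2^{-L}f(y)[\phi_y]=2^{-L}\sum_{u,u'}\hat f(u+u')\,|u,u\rangle\langle u',u'| .
\]

Next we bound $N(\omega)$. The Schmidt rank of $\Psi'_n$ across $A$ is at most $2^L$, so the first term of $\omega$ contributes at most $3\gamma$, by Lemma \ref{sep}. The diagonal part of $\alpha$ is a separable state. For $u\ne u'$, the operator $|u,u\rangle\langle u',u'|+|u',u'\rangle\langle u,u|$ is a difference of two pure states of Schmidt rank two. By the proof of Lemma \ref{sep}, it is a difference of separable operators of total trace at most $12$. There are $2^{L-1}$ unordered pairs with a given sum $w\ne0$. Thus $N(\alpha\otimes\beta)\le6\sum_w\hat f(w)$, and $N(\omega)\le9\ell^q$.

Now let $T_n$ be any effects with $\langle\Psi_n,T_n\Psi_n\rangle\to1$. Then $\Tr(\omega T_n)\ge2^{-L}\gamma(1-o(1))$, and so
\[
|T_n|_t\ge\frac{1-o(1)}{18}\,2^{-L}\gamma\,\ell^{-q(1-1/t)}.
\]
Letting $n\to\infty$ and then $\delta\to0$, we obtain
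\begin{align}\label{low}
g_t(x)\ge\frac{x_i}\ell\Big(\frac{\log\ell}t+2c_\ell\Big).
\end{align}

It remains to choose $\ell$. We have $c_\ell\to\log\kappa_i$ as $\ell\to\infty$. Indeed, $\bar y\to\kappa_i$ in probability, $1/\ell\le|\bar y|\le1$, and the event $\bar y<\kappa_i/2$ has exponentially small probability. Let $\ell$ be the least odd integer with $\ell\ge\kappa_i^{-t(2+\eta)}$. For large $t$, the bracket in (\ref{low}) is at least $\eta|\log\kappa_i|/2$, while $\ell\le3\kappa_i^{-t(2+\eta)}$. Therefore $g_t(x)\ge x_i\kappa_i^{2t(1+\eta)}$ for all $t$ above a threshold depending only on $\kappa_i$ and $\eta$.
\end{proofof}

\begin{proofof}{Proof of Theorem \ref{main}}
We first prove (ii), using the cones $K_X=\PPT_X$. Lemma \ref{key} shows that, for $x\ne0$,
\begin{align}\label{rate}
\lim_{t\to\infty}e_t(\Psi^x)=|x|\log2,\qquad
\lim_{t\to\infty}g_t(x)^{1/(2t)}=\max\{\kappa_i\mid x_i>0\}.
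\end{align}
Suppose that a countable family generates every $\psi_\kappa$. It has only countably many finite subfamilies, so one of them, say $\chi_1,\ldots,\chi_m$, generates $\psi_\kappa$ for infinitely many $\kappa$. Take $M=m+1$ distinct such values $\kappa_i$. Then $\psi_{\kappa_i}^1$ is equivalent to $\chi^{z^{(i)}}$ for some $z^{(i)}\in\rr_+^m$, where $\chi^z:=\chi_1^{z_1}\cdots\chi_m^{z_m}$.

The vectors $z^{(i)}$ are linearly dependent. So there are $x,x'\in\rr_+^M$ with disjoint supports, not both zero, such that
\[
z:=\sum_ix_iz^{(i)}=\sum_ix'_iz^{(i)}.
\]
Run the protocols for the $\psi_{\kappa_i}$ in parallel, the $i$-th with block length $\lfloor nx_i\rfloor$. Their tensor product is a PPT operation, so $\Psi^x$ is equivalent to $\chi^z$. The same holds for $\Psi^{x'}$. By Proposition \ref{mono}, $e_t(\Psi^x)=e_t(\Psi^{x'})$ for all $t$. The first limit in (\ref{rate}), which also holds for $x=0$, gives $|x|=|x'|>0$. Hence $g_t(x)=g_t(x')$ for all $t$. The second limit now contradicts the disjointness of the supports.

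Admissible channels need not be closed under tensor products, so for (i) we count dimensions instead. Suppose that pure states $\chi_1,\ldots,\chi_m$ generate all pure states. Product states can be added and removed by admissible channels. We may therefore assume $\sum_Xs_X(\chi_j^1)>0$ for every $j$. Put $M=m+1$ and $\eta=1/(16M^2)$. For $1\le i\le M$ and a large number $R$, set
\[
\kappa_i=e^{-i/2},\qquad t_i=R(2M-i),\qquad b_i=e^{R(2Mi-i^2/2)}.
\]
Then $b_j\kappa_j^{2t_i}=e^{R(i^2-(i-j)^2)/2}$ and $\eta t_ij\le R/8$. For $x$ in the box $Q=\prod_j[0,b_j]$, Lemma \ref{key} gives
\begin{align*}
g_{t_i}(x)&\le\lambda_i:=M\eta^{-1}e^{R(i^2/2-3/8)}&&\text{if }x_i=0,\\
g_{t_i}(x)&\ge\lambda'_i:=e^{R(i^2/2-1/8)}&&\text{if }x_i=b_i .
\end{align*}
Fix $R$ so large that all $t_i\ge t_0$ and all $\lambda_i<\lambda'_i$.

The Poincar\'e-Miranda theorem \cite{ku} states that a continuous map from a box in $\rr^M$ to $\rr^M$ has a zero if, for each $i$, its $i$-th component is $\le0$ on the lower $i$-th face and $\ge0$ on the upper one. The map $G=(g_{t_1},\ldots,g_{t_M})$ is continuous by Proposition \ref{mono}. Applying the theorem to $G$ minus a constant, we get
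\begin{align}\label{box}
G(Q)\supset\prod_i[\lambda_i,\lambda'_i].
\end{align}

On the other hand, let $x\in Q$ be rational, and let $k\ge1$ be an integer such that $kx$ is integral. The pure state $\bigotimes_i\psi_{\kappa_i}^{\otimes kx_i}$ is equivalent to $\chi^{kz}$ for some $z\in\rr_+^m$. By Proposition \ref{mono} and Lemma \ref{ent}, $\Psi^x$ and $\chi^z$ have the same values of all $e_t$ and $s_X$. The equality of the $s_X$ confines $z$ to a compact set $Q'\subset\rr_+^m$ independent of $x$. Moreover $G(x)=H(z)$, where
\[
H(z):=\big(s_A(\chi^z)-e_{t_i}(\chi^z)\big)_{i=1}^M
\]
is Lipschitz. As $H(Q')$ is compact and $G$ is continuous, $G(Q)\subset H(Q')$. But a Lipschitz image of a subset of $\rr^m$ has Lebesgue measure zero in $\rr^{m+1}$. This contradicts (\ref{box}).
\end{proofof}

\begin{rem}\rm
The class of channels in (i) cannot be enlarged much. Suppose, in the manner of \cite{bp}, that the image of a state in $\Sep_X$ need only be dominated by an element of $\Sep_X$ of trace $e^{o(n)}$. Then pure sources $\Theta,\Xi$ with the same three entropies are equivalent, so the three EPR pairs generate every pure state.

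To see this, apply the typical projections of the three one-party marginals to $\Theta_n$ and $\Xi_n$. Call the results $v_n,w_n$, and normalize $w_n$. With a product state $\pi$, let
\[
\Lambda_n(\omega)=\Tr(\omega[v_n])\,[w_n]+\Tr(\omega(1-[v_n]))\,\pi .
\]
For a state $\omega\in\Sep_X$ we have $\Tr(\omega[v_n])\le e^{-n(s_X-\delta)}$. By Lemma \ref{sep}, $[w_n]$ is dominated by an element of $\Sep_X$ of trace at most $2e^{n(s_X+\delta)}$. Now let $\delta$ tend to zero slowly with $n$.
\end{rem}

\section{Size and pressure}\label{sp}
It remains to prove Propositions \ref{mono} and \ref{pres}.
\begin{proofof}{Proof of Proposition \ref{mono}}
If $\Lambda$ is admissible and $T$ is an effect, then $\Lambda^*(T)$ is an effect, and
\begin{align}\label{dual}
|\Lambda^*(T)|_t\le|T|_t .
\end{align}
This holds because $\Lambda$ preserves $K_C$ and the trace, and contracts $N$. It applies in particular to discarding a tripartite tensor factor.

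Conversely, let $\theta$ be a state on a tripartite system of dimension $d$, and $T$ an effect on a larger system having this one as a tensor factor. Define an effect $T'$ by $\Tr(\omega T')=\Tr((\omega\otimes\theta)T)$. We have $\theta\le d\cdot(1/d)$, and tensoring with the state $1/d$ is admissible. Hence
\begin{align}\label{app}
|T'|_t\le d\,|T|_t .
\end{align}

Let $d_i$ be the dimension of the system of $\theta_i$. By (\ref{dual}) and (\ref{app}), an effect for $\bigotimes_i\theta_i^{\otimes k_i}$ yields an effect for $\bigotimes_i\theta_i^{\otimes k'_i}$ with the same expectation, whose size is larger by a factor of at most $\prod_id_i^{|k_i-k'_i|}$. So $e_t$ depends neither on the realization nor on factors with exponent zero, and
\[
\big|e_t(\theta^x)-e_t(\theta^{x'})\big|\le\sum_i|x_i-x'_i|\log d_i .
\]
The trivial source has $e_t=0$, so $e_t$ is finite.

Let $c>0$. If $\Theta_n$ realizes $\theta^x$, then $\Theta_{\lceil cn\rceil}$ realizes $\theta^{cx}$. Using the effects $T_{\lceil cn\rceil}$, we get $e_t(\theta^{cx})\ge c\,e_t(\theta^x)$. The same inequality for $1/c$ gives equality.

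Finally, suppose that $\Theta\to\Xi$ by admissible channels $\Lambda_n$, and that $\Tr(\Xi_nT_n)\to1$. Then the expectation of $\Lambda_n^*(T_n)$ in $\Theta_n\otimes{\rm GHZ}^{\otimes j_n}$ tends to $1$. By (\ref{dual}), $e_t(\Theta)\ge e_t(\Xi)$.
\end{proofof}

For the pressure we use Bonami's hypercontractive inequality \cite{bo}. It states that for every real function $f$ on $\{\pm1\}^L$ and $0<\eta\le1$,
\begin{align}\label{bon}
\Big(\sum_w\eta^{|w|}\hat f(w)^2\Big)^{1/2}\le\Big(2^{-L}\sum_y|f(y)|^{1+\eta}\Big)^{1/(1+\eta)},
\end{align}
where $|w|$ is the Hamming weight.
\begin{proofof}{Proof of Proposition \ref{pres}}
Let $\sigma$ be a state on $AB$, and put $\nu=\|\sigma^{\Gamma_A}\|_1$. Define
\[
f(y):=2^L\langle\phi_y,\sigma\phi_y\rangle=\sum_{u,u'}y^{u+u'}\langle u,u|\sigma|u',u'\rangle .
\]
Then $f\ge0$ and $2^{-L}\sum_yf(y)\le1$. For any phases $\zeta_{u,u'}$, the operator $W=\sum\zeta_{u,u'}|u,u'\rangle\langle u',u|$ is unitary, and
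\[
\Tr(\sigma^{\Gamma_A}W)=\sum_{u,u'}\zeta_{u,u'}\langle u,u|\sigma|u',u'\rangle .
\]
Choosing the phases suitably, we obtain
\[
\max_yf(y)\le\sum_w|\hat f(w)|\le\sum_{u,u'}|\langle u,u|\sigma|u',u'\rangle|\le\nu .
\]
Hence the right hand side of (\ref{bon}) is at most $\nu^{\eta/(1+\eta)}$.

Put $\rho=\bigotimes_i\rho_{\kappa_i}$ and $\kappa^w=\prod_i\kappa_i^{w_i}$. Since $\rho=\sum_y\prod_i\frac{1+\kappa_iy_i}2\,[\phi_y]$, we have
\[
\Tr(\sigma\rho)=2^{-L}\sum_w\kappa^w\hat f(w).
\]
Let $\beta=(1+\eta)/t\in(0,1)$, and write
\[
\kappa^w|\hat f(w)|=|\hat f(w)|^{1-\beta}\cdot\big(\eta^{|w|/2}|\hat f(w)|\big)^\beta\cdot\kappa^w\eta^{-\beta|w|/2}.
\]
H\"older's inequality with exponents $1/(1-\beta)$, $2/\beta$, $2/\beta$, together with (\ref{bon}), gives
\[
\sum_w\kappa^w|\hat f(w)|\le\nu^{1-\beta}\,\nu^{\beta\eta/(1+\eta)}\prod_{i=1}^L\Big(1+\frac{\kappa_i^{2/\beta}}\eta\Big)^{\beta/2}.
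\]
The total exponent of $\nu$ is $1-\beta/(1+\eta)=1-1/t$. Therefore
\[
\Tr(\sigma\rho)\le2^{-L}\nu^{1-1/t}\exp\Big(\frac1\eta\sum_{i=1}^L\kappa_i^{2t/(1+\eta)}\Big),
\]
which is the claim.
\end{proofof}

\end{document}
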